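\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Brill-Noether Generality of Explicit Smooth Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a cyclic cover of degree $g$ of an elliptic curve, totally ramified at two points $P,Q$ and unramified elsewhere, is a Brill-Noether general curve of genus $g$, unless $P-Q$ is torsion of order less than $\lfloor (g+3)/2\rfloor$. This gives a smooth Brill-Noether general curve of each genus with an equation $w^g=f$. More generally, we compute the dimension of $W^r_d(C)$, in any characteristic, for every smooth curve $C$ in a linear system whose general member was studied by Farkas and Tarasca \cite{FT}. The proof of generality uses no degeneration. As an application, for $q\geq 5$ there are smooth Brill-Noether general curves over $\mathbb F_q$ of every genus $g\leq 2q+2$.
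\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth curve of genus $g\geq 2$ over an algebraically closed field $k$, and let $W^r_d(C)$ be the variety of line bundles of degree $d$ on $C$ with at least $r+1$ independent sections. We call $C$ \textbf{Brill-Noether general} if, whenever $r\geq 0$ and $g-d+r\geq 1$, this variety has dimension
$$\rho_{g,r,d}=g-(r+1)(g-d+r),$$
negative dimension meaning that it is empty. If $\rho_{g,r,d}\geq0$, then $W^r_d(C)$ is nonempty of dimension at least $\rho_{g,r,d}$ for every $C$ \cite{KL}. Griffiths and Harris \cite{GH} proved that the Brill-Noether general curves form a dense open subset of $\mathcal M_g$. Their proof, like most later ones, degenerates the curve. One may use irreducible nodal curves, curves of compact type \cite{EH,Oss}, or tropical curves \cite{CDPR}. One may also use binary curves, by the theorem of He \cite{He}, which was proved for $r\leq 2$ by Caporaso \cite{Cap}. Lazarsfeld \cite{Laz} works instead on a K3 surface of Picard rank one.

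These arguments say little about which smooth curves lie in the open set, apart from those very close to the boundary or on a sufficiently general surface. The problem of writing down such a curve in high genus is raised in \cite{HM}, for the stronger Petri condition. Arbarello, Bruno, Farkas and Sacc\`a \cite{ABFS} found an explicit linear system of plane curves over $\mathbb Q$ whose general member is Petri general. Farkas and Tarasca \cite{FT} found one on an elliptic ruled surface whose general member satisfies the Brill-Noether theorem with two marked points. In both cases a proper closed subset of the linear system, which is not described, has to be avoided. This is a serious restriction over a finite field, where that subset may contain every rational point.

In this paper we give a criterion that applies to an individual smooth curve. For $N\geq 2$ put
\begin{equation}\label{eq:rhoN}
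\rho^N_{g,r,d}=g-\min_{0\leq \ell\leq \min\{r,\,g-d+r-1\}}\big\{(r+1-\ell)(g-d+r-\ell)+\ell N\big\},
\end{equation}
and put $\rho^\infty_{g,r,d}=\rho_{g,r,d}$. By Pflueger \cite{Pfl} and Jensen--Ranganathan \cite{JR}, the number $\rho^N_{g,r,d}$ is the dimension of $W^r_d$ on a general complex curve of genus $g$ and gonality $N$.

\begin{thm}\label{thm:intro}
Let $\pi\colon C\to E$ be a morphism of degree $g$ from a smooth curve of genus $g\geq 2$ to an elliptic curve, in any characteristic. Suppose there are points $P\neq Q$ on $C$ such that $\cO_C(P-Q)$ is the pullback of a line bundle on $E$, and let $N\leq\infty$ be its order in $\Pic(C)$. Then
$$\dim W^r_d(C)\leq \rho^N_{g,r,d}$$
whenever $r\geq 0$ and $g-d+r\geq 1$. Moreover, $C$ is Brill-Noether general if and only if $N\geq\lfloor (g+3)/2\rfloor$.
\end{thm}

The full statement is Theorem \ref{thm:main}, which also allows ramification conditions at $P$ and $Q$. Every smooth member of the linear system of \cite{FT} satisfies the hypothesis, and for these curves the inequality is an equality (Corollary \ref{cor:equality}). When $N$ is finite, this can be compared with the result of Farkas, Feyzbakhsh and Rojas \cite[Theorem 8.2]{FFR} on the general member of a linear system on a Halphen surface.

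The proof restricts the theta divisor of $C$ to the translates of $\pi^*\Pic^0(E)$. We take this idea from the theory of elliptic solitons, where the zeros of the restricted theta function are the particles of an integrable system \cite{Kri,KZ}. In that setting Treibich \cite{Tre} studied the Brill-Noether condition for complex tangential covers, in which a tangent vector takes the place of the pair $P,Q$. Tangential covers cannot be used in small characteristic; see Remark \ref{rem:limits}. In our situation, the residue theorem shows that no translate is contained in the theta divisor. Restriction therefore defines a morphism from $\Pic^{g-1}(C)$ to the $g$-th symmetric power of an elliptic curve, and this morphism is finite. When $N$ is large, a line bundle in $W^r_d(C)$ forces $(r+1)(g-d+r)$ of the $g$ points into prescribed positions, and only $\rho_{g,r,d}$ of them can move.

Our first application is an equation for a Brill-Noether general curve.

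\begin{cor}\label{cor:cyclic}
Let $g\geq 2$ be invertible in $k$. Let $E$ be an elliptic curve with origin $O$, and let $\eta\in E(k)$ have order at least $\lfloor (g+3)/2\rfloor$, possibly infinite, with $[g]\eta\neq O$. Let $f$ be a function on $E$ with divisor $([g]\eta)+(g-1)(O)-g(\eta)$. Then the smooth curve defined by
$$w^g=f$$
has genus $g$ and is Brill-Noether general.
\end{cor}

\begin{proof}
By Proposition \ref{prop:surface} and Lemma \ref{lem:smooth} (1), Theorem \ref{thm:intro} applies to this curve with $N$ equal to the order of $\eta$.
\end{proof}

For instance, $\eta=(0,0)$ has infinite order on $y^2+y=x^3-x$. Let $l_j=0$ be the line through $\eta$ and $[j]\eta$ (the tangent line if $j=1$), and let $v_j=0$ be the vertical line through $[j]\eta$. Then for every $g\geq 2$ the equations
$$y^2+y=x^3-x,\qquad w^g=\prod_{j=1}^{g-1}\frac{v_{j+1}}{l_j}$$
define a curve over $\mathbb Q$ whose smooth model is Brill-Noether general of genus $g$. Over $\overline{\mathbb Q}$ it has an automorphism of order $g$.

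The second application concerns small fields. We know of no earlier bound, polynomial in $g$, on the size of a finite field that guarantees a smooth Brill-Noether general curve of genus $g$.

\begin{cor}\label{cor:fields}
Let $q\geq 5$ be a prime power and let $g\geq 2$.

(1) If $g\leq 2q+2$, there is a smooth Brill-Noether general curve of genus $g$ over $\mathbb F_q$. Over an infinite field there is such a curve for every $g$.

(2) If $2\leq N\leq 2\sqrt q$ and $g\geq 2N-3$, there is a smooth curve $C$ over $\mathbb F_q$ of genus $g$ and gonality $N$ such that $\dim W^r_d(C)=\rho^N_{g,r,d}$ whenever $r\geq 0$ and $g-d+r\geq 1$.
\end{cor}

\begin{proof}
Suppose that an elliptic curve over a field with at least five elements has a rational point of order $N\geq 2$. By Proposition \ref{prop:surface} and Lemma \ref{lem:smooth} (2), there is a smooth curve $C_c$ of genus $g$ over that field to which Theorem \ref{thm:intro} and Corollary \ref{cor:equality} apply with this $N$. So we only need to find the point.

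If $t$ is prime to $q$ and $|t|\leq 2\sqrt q$, then some elliptic curve over $\mathbb F_q$ has a cyclic group of rational points of order $q+1-t$ \cite{Wat,Ruc}. Taking $t=-1$ gives a point of order $q+2$, and $q+2\geq \lfloor (g+3)/2\rfloor$ when $g\leq 2q+2$. Over an infinite field, take $\eta=(0,0)$ on $y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x$. The conditions that this curve be smooth and that $\eta$ have order greater than $g$ define a nonempty open subset of $\mathbb A^4$, which has a rational point. This proves (1).

For (2), the interval $[q+1-2\sqrt q,\,q+1+2\sqrt q]$ contains two consecutive multiples of $N$, say $q+1-t$ and $q+1-t'$. If the characteristic $p$ divided both $t$ and $t'$, it would divide $N$, and then $t\equiv 1\pmod p$, a contradiction. Hence one of these multiples is the order of a cyclic group $E(\mathbb F_q)$.
\end{proof}

\subsection*{Conventions.} Curves are projective, and smooth curves are geometrically connected. For a curve over an arbitrary field, gonality and Brill-Noether generality refer to the algebraic closure. A bound $\dim Y\leq n$ or an equality $\dim Y=n$ with $n<0$ means that $Y$ is empty.

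\section{Marked elliptic covers and the restricted theta divisor}

In this section we first construct curves that satisfy the hypothesis of Theorem \ref{thm:intro}. We then define, for any such curve, the finite morphism mentioned in the introduction.

\subsection{Marked elliptic covers.}

\begin{defn}
A \textbf{marked elliptic cover} of genus $g\geq 2$ is a tuple $(C,\pi,P,Q)$, where $C$ is a smooth curve of genus $g$, the map $\pi\colon C\to E$ has degree $g$ with $E$ an elliptic curve, and $P\neq Q$ are points of $C$ with $\cO_C(P-Q)\in\pi^*\Pic^0(E)$. Its \textbf{order} is the order $N\in\{2,3,\dots,\infty\}$ of $\cO_C(P-Q)$ in $\Pic(C)$.
\end{defn}

We use the linear system of \cite[\S 2]{FT}. Let $E$ be an elliptic curve and $\eta\neq O$ a point on it. Write $x_j=[j]\eta$ and $M=\cO_E(x_1-x_0)$. Then $\cO_E(x_0)\otimes M^j\cong\cO_E(x_j)$. Choose a nonzero section $\theta_j$ of this bundle; it has a single simple zero, at $x_j$.

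Let $\varpi\colon S\to E$ be the $\mathbb P^1$-bundle with $\varpi_*\cO_S(1)=\cO_E\oplus M$. The two summands give homogeneous coordinates
$$Y\in H^0(S,\cO_S(1)),\qquad X\in H^0(S,\cO_S(1)\otimes\varpi^*M^{-1})$$
on the fibers. For $c=(c_0,\dots,c_g)\in k^{g+1}$ with $c_0c_g\neq 0$, let $C_c\subset S$ be the zero scheme of
\begin{equation}\label{eq:curve}
\sum_{j=0}^g c_j\theta_jX^jY^{g-j}\in H^0\big(S,\cO_S(g)\otimes\varpi^*\cO_E(x_0)\big),
\end{equation}
and let $\pi\colon C_c\to E$ be the projection. The scheme $C_c\cap\{X=0\}$ is given by $\theta_0=0$ on a section of $\varpi$, so it is a reduced point $P$. Likewise $C_c\cap\{Y=0\}$ is a reduced point $Q$, lying over $x_g$. In particular $P\neq Q$, and $C_c$ is nonsingular at both points. If $E$, $\eta$ and $c$ are defined over a subfield of $k$, the whole construction can be made over that subfield.

\begin{prop}\label{prop:surface}
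If $C_c$ is nonsingular, then $(C_c,\pi,P,Q)$ is a marked elliptic cover of genus $g$, and its order is the order of $\eta$.
\end{prop}

\begin{proof}
Write $C=C_c$. We have $\varpi_*\cO_S(-g)=0$ and $R^1\varpi_*\cO_S(-g)\cong\bigoplus_{j=1}^{g-1}M^{-j}$. Pushing forward the ideal sequence of $C$ therefore gives
$$0\longrightarrow\cO_E\longrightarrow\pi_*\cO_C\longrightarrow\bigoplus_{j=1}^{g-1}\cO_E(-x_j)\longrightarrow 0.$$
Hence $\chi(\cO_C)=1-g$, and $h^0(C,\pi^*\xi)=h^0(E,\xi)$ for every $\xi\in\Pic^0(E)$. It follows that $C$ is connected of genus $g$ and that $\pi^*$ is injective on $\Pic^0(E)$. The degree of $\pi$ is $g$ by \eqref{eq:curve}. Finally, $X/Y$ is a rational section of $\pi^*M^{-1}$ with divisor $P-Q$, and $M$ has the same order as $\eta$.
\end{proof}

\subsection{Smooth members.}

The rational function $f=\theta_g\theta_0^{g-1}\theta_1^{-g}$ on $E$ has divisor $(x_g)+(g-1)(x_0)-g(x_1)$. After rescaling $\theta_g$, it is any prescribed function with this divisor.

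\begin{lem}\label{lem:smooth}
(1) Suppose $g$ is invertible in $k$ and $x_g\neq x_0$. Then the curve $\theta_0Y^g-\theta_gX^g=0$ is nonsingular, and its function field is $k(E)(w)$ with $w^g=f$.

(2) In any characteristic and for any $\eta\neq O$, the curve
$$\theta_0Y^g+\theta_1XY^{g-1}+\gamma\,\theta_gX^g=0$$
is nonsingular for all but at most three values of $\gamma\in k^*$.
\end{lem}

\begin{proof}
It suffices to examine points with $XY\neq 0$. Trivialize $M$ and $\cO_E(x_0)$ near a point $x\in E$, so that the $\theta_j$ become functions and $z=X/Y\neq 0$ is a coordinate on the fibers. A prime denotes the derivative with respect to a local parameter at $x$.

(1) At a singular point we would have $\theta_0=\theta_gz^g$ and $g\theta_gz^{g}=0$. This is impossible, since $\theta_0$ and $\theta_g$ have no common zero. The rational function $w=\theta_0Y/(\theta_1X)$ generates the function field over $k(E)$ and satisfies $w^g=f$.

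(2) Let $(x,z)$ be a singular point and put $G=\gamma\theta_gz^g$. The vanishing of the equation and of its derivative in $z$ gives
\begin{equation}\label{eq:sing1}
\theta_0=(g-1)G,\qquad \theta_1z=-gG
\end{equation}
at this point. Since $\theta_0$ and $\theta_1$ have no common zero, $G\neq 0$. The derivative along $E$ gives
\begin{equation}\label{eq:sing2}
\theta_0'+\theta_1'z+G\,\theta_g'/\theta_g=0.
\end{equation}

Suppose first that $g(g-1)\neq 0$ in $k$. By \eqref{eq:sing1} none of $\theta_0,\theta_1,\theta_g$ vanishes at $x$, and \eqref{eq:sing2} says that $df/f$ vanishes at $x$. The residue of $df/f$ at $x_0$ is $g-1$ or $g$, so this form is nonzero. It has at most three poles, all simple, and hence at most three zeros. Moreover $x$ determines $\gamma$, because \eqref{eq:sing1} gives $\gamma f(x)=(g-1)^{g-1}/(-g)^g$.

Suppose $g=0$ in $k$. Then $x=x_1$ and $G=-\theta_0(x_1)$. As $\theta_1'(x_1)\neq0$, equation \eqref{eq:sing2} determines $z$. Hence it determines $\gamma=G/(\theta_gz^g)$.

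Suppose $g=1$ in $k$. Then $x=x_0$ and $G=-\theta_1(x_0)z$. Now \eqref{eq:sing2} is a linear equation in $z$, independent of $\gamma$, with nonzero constant term $\theta_0'(x_0)$. So again there is at most one possible $z$, and at most one possible $\gamma$.
\end{proof}

\subsection{The restricted theta divisor.}

Now let $(C,\pi,P,Q)$ be any marked elliptic cover, of genus $g$ and order $N$. Write $\widehat E=\Pic^0(E)$, with the group law written multiplicatively, and fix $\varepsilon\in\widehat E$ with $\pi^*\varepsilon\cong\cO_C(P-Q)$. For a line bundle $B$ on $C$ and $\xi\in\widehat E$, put $B_\xi=B\otimes\pi^*\xi$.

\begin{lem}\label{lem:translate}
For every $B\in\Pic^{g-1}(C)$ there is $\xi\in\widehat E$ with $h^0(B_\xi)=0$.
\end{lem}

\begin{proof}
Suppose $h^0(B_\xi)>0$ for all $\xi$. By Riemann-Roch the same holds for $B'=K_C\otimes B^{-1}$, which also has degree $g-1$. Let $U(B)\subset \widehat E$ be the set of $\xi$ such that all sections of $B_\xi$ vanish at $P$, and define $U(B')$ in the same way. The condition is $h^0(B_\xi(-P))=h^0(B_\xi)$, so these sets are constructible by semicontinuity. Each of them is therefore finite or cofinite.

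For every $\xi$ we have
$$B_\xi\otimes B'_{\varepsilon\xi^{-1}}\cong K_C(P-Q).$$
A differential cannot have a single simple pole, so all sections of this line bundle vanish at $P$. Hence $\xi\in U(B)$ or $\varepsilon\xi^{-1}\in U(B')$. One of the two sets is thus cofinite. Exchanging $B$ and $B'$ if necessary, we may assume it is $U(B)$.

Choose $\xi$ such that $\xi\varepsilon^{-j}\in U(B)$ for all $0\leq j\leq g-1$. Let $\sigma$ be a nonzero section of $B_\xi$, and let $j$ be its order of vanishing at $P$. Then $0\leq j\leq g-1$, and $\sigma$ defines a section of
$$B_\xi(-jP+jQ)\cong B_{\xi\varepsilon^{-j}}$$
that does not vanish at $P$. This contradicts the choice of $\xi$.
\end{proof}

\begin{prop}\label{prop:finite}
There is a finite morphism
$$Z\colon\Pic^{g-1}(C)\longrightarrow\Sym^g\widehat E$$
such that each $\xi\in\widehat E$ appears in the divisor $Z(B)$ with multiplicity at least $h^0(B_\xi)$.
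\end{prop}

\begin{proof}
Let $\Theta=W^0_{g-1}(C)$ be the theta divisor. Pull it back along the map
$$\Pic^{g-1}(C)\times\widehat E\longrightarrow\Pic^{g-1}(C),\qquad (B,\xi)\longmapsto B_\xi.$$
By Lemma \ref{lem:translate} the pullback contains no fiber $\{B\}\times\widehat E$, so it is a relative effective Cartier divisor over $\Pic^{g-1}(C)$. Let $Z(B)$ be its fiber over $B$.

Under the principal polarizations of $\Pic^0(C)$ and $\widehat E$, the dual of $\pi^*$ is the norm map. Hence the polarization of $\widehat E$ defined by $Z(B)$ is $\mathrm{Nm}_\pi\circ\pi^*$, which is multiplication by $\deg\pi=g$. Thus $\deg Z(B)=g$, and we obtain the morphism $Z$.

Locally on $\Pic^{g-1}(C)$, the divisor $\Theta$ is defined by the determinant of a square matrix of regular functions whose kernel at a point $L$ is $H^0(C,L)$ (cf. \cite[Ch. IV]{ACGH}). Along a smooth curve, the determinant of a matrix vanishes to order at least its corank. This gives the bound on multiplicities.

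If $Z$ were not finite, it would take a constant value $Z_0$ on some complete curve $T\subset\Pic^{g-1}(C)$. For $\xi$ outside the support of $Z_0$, the complete curve $\{B_\xi: B\in T\}$ would then be disjoint from $\Theta$. This is impossible because $\Theta$ is ample.
\end{proof}

\section{The proof of the main theorem}

We now deduce Theorem \ref{thm:intro} from Proposition \ref{prop:finite}. The method is to twist a given line bundle to degree $g-1$ in all possible ways using $P$ and $Q$, and to add up the numbers of sections.

\begin{nota}
Let $(C,\pi,P,Q)$ be a marked elliptic cover of genus $g$ and order $N$. Fix a degree $d$ and put $t=g-1-d$. For $L\in\Pic^d(C)$ and $j\in\mathbb Z$, let
$$L_j=L\big(jP+(t-j)Q\big)\in\Pic^{g-1}(C).$$
A \textbf{window} is a finite interval $J\subset\mathbb Z$ with at most $N$ elements.
\end{nota}

\begin{lem}\label{lem:count}
Let $J$ be a window and let $(m_j)_{j\in J}$ be nonnegative integers. Then the closed set
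$$\{L\in\Pic^d(C): h^0(L_j)\geq m_j\text{ for all }j\in J\}$$
has dimension at most $g-\sum_{j\in J}m_j$.
\end{lem}

\begin{proof}
We have $L_j\cong L_0\otimes\pi^*\varepsilon^j$, and the points $\varepsilon^j$ for $j\in J$ are distinct. Put $m=\sum m_j$. By Proposition \ref{prop:finite}, for $L$ in this set the divisor $Z(L_0)$ contains the fixed divisor $\sum m_j(\varepsilon^j)$ of degree $m$. If $m>g$, the set is therefore empty. Otherwise the finite map $L\mapsto Z(L_0)$ sends it into a copy of $\Sym^{g-m}\widehat E$.
\end{proof}

Here is the full form of the theorem.

\begin{thm}\label{thm:main}
Let $(C,\pi,P,Q)$ be a marked elliptic cover of genus $g$ and order $N$.

(i) If $r\geq 0$ and $g-d+r\geq 1$, then $\dim W^r_d(C)\leq\rho^N_{g,r,d}$.

(ii) The curve $C$ is Brill-Noether general if and only if $N\geq\lfloor(g+3)/2\rfloor$.

(iii) Suppose $N\geq g+d$. Let $0\leq a_0<\cdots<a_r\leq d$ and $0\leq b_0<\cdots<b_r\leq d$. The set of $L\in\Pic^d(C)$ that carry a linear series $(L,V)$ of rank $r$ with vanishing sequence at least $a_\bullet$ at $P$ and at least $b_\bullet$ at $Q$ has dimension at most
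$$\rho_{g,r,d}-\sum_{i=0}^r(a_i-i)-\sum_{i=0}^r(b_i-i).$$
\end{thm}

\begin{proof}
(i) Put $n=r+1$ and $s=g-d+r$, so that $t=s-n$. Passing from $L$ to $K_C\otimes L^{-1}$ exchanges $n$ and $s$ and does not change \eqref{eq:rhoN}. We may therefore assume $t\geq 0$. By Lemma \ref{lem:count}, it is enough to find a window $J$, lower bounds $h^0(L_j)\geq m_j$ valid on $W^r_d(C)$, and an integer $0\leq\ell\leq n-1$ such that
\begin{equation}\label{eq:goal}
\sum_{j\in J}m_j=(n-\ell)(s-\ell)+\ell N.
\end{equation}
Here $\ell N$ is read as $0$ when $\ell=0$. Subtracting a point lowers $h^0$ by at most one, and adding a point does not lower it. Hence for $L\in W^r_d(C)$ we have
\begin{equation}\label{eq:trapezoid}
h^0(L_j)\geq
\begin{cases}
n+j,& j\leq 0,\\
n,& 0\leq j\leq t,\\
n-(j-t),& j\geq t.
\end{cases}
\end{equation}
There are three cases.

1) Assume $N\geq t+2n-1$. Take $J=[1-n,\,t+n-1]$, and let $m_j$ be the right side of \eqref{eq:trapezoid}. Then
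$$\sum_{j\in J}m_j=n(t+1)+n(n-1)=ns,$$
which is \eqref{eq:goal} with $\ell=0$.

2) Assume $t<N<t+2n-1$. Write $N=t+1+a+b$ with $a\geq 0$ and $b\in\{a,a+1\}$. Then $a\leq n-2$ and $b\leq n-1$. Take $J=[-a,\,t+b]$, which has $N$ elements, and again let $m_j$ be given by \eqref{eq:trapezoid}. Then
$$\sum_{j\in J}m_j=nN-\binom{a+1}{2}-\binom{b+1}{2}=nN-(a+1)b.$$
For $\ell=n-1-a$ the right side of \eqref{eq:goal} is
$$(a+1)(t+a+1)+(n-1-a)N=nN-(a+1)b,$$
as required.

3) Assume $N\leq t$. Let $\phi$ be a function on $C$ with divisor $NP-NQ$. If a line bundle $L'$ has a nonzero section, then $h^0(L'(NQ))>h^0(L')$: take a section of $L'$ of least order at $Q$ and multiply it by $\phi$. So on $J=[0,N-1]$ we may take
$$m_j=n+\Big\lfloor\frac{t-j}{N}\Big\rfloor.$$
The sum of $\lfloor i/N\rfloor$ over $N$ consecutive integers $i$ equals the smallest of these integers. Thus
$$\sum_{j\in J}m_j=nN+(t-N+1)=(t+1)+(n-1)N,$$
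which is \eqref{eq:goal} with $\ell=n-1$. This proves (i).

\smallskip
(ii) If $N<\lfloor(g+3)/2\rfloor$, then $\cO_C(NP)\in W^1_N(C)$ although $\rho_{g,1,N}=2N-g-2<0$. So $C$ is not Brill-Noether general.

Now suppose $N\geq\lfloor(g+3)/2\rfloor$, so that $2N\geq g+2$. We claim that each term $(n-\ell)(s-\ell)+\ell N$ in \eqref{eq:rhoN} is at least $\min\{ns,g+1\}$. This is clear for $\ell=0$ and for $\ell\geq 2$. Let $\ell=1$, so that $n,s\geq 2$. If $N\geq n+s-1$, the term is at least $ns$. Otherwise
$$(n-1)(s-1)\geq n+s-3\geq N-1,$$
and the term is at least $2N-1\geq g+1$. This proves the claim. By (i), the variety $W^r_d(C)$ is empty if $\rho_{g,r,d}<0$, and otherwise has dimension at most $\rho_{g,r,d}$. The opposite inequality is the existence theorem \cite{KL}.

\smallskip
(iii) Let $(L,V)$ be such a linear series. Choose a basis $\sigma_0,\dots,\sigma_r$ of $V$ adapted to both the vanishing flag at $P$ and the vanishing flag at $Q$. Let $\alpha_i$ and $\beta_i$ be the orders of $\sigma_i$ at $P$ and $Q$. Up to reordering, $(\alpha_i)$ and $(\beta_i)$ are the two vanishing sequences of $V$.

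The section $\sigma_i$ lies in $H^0(L_j)$ exactly when $-\alpha_i\leq j\leq t+\beta_i$. All such $j$ belong to $J=[-d,\,g-1]$, which is a window since $N\geq g+d$. Let $m_j$ be the number of $i$ with $-\alpha_i\leq j\leq t+\beta_i$. Then $h^0(L_j)\geq m_j$, and
$$\sum_{j\in J}m_j\geq\sum_{i=0}^r(\alpha_i+\beta_i+g-d)\geq(r+1)(g-d+r)+\sum_{i=0}^r(a_i-i)+\sum_{i=0}^r(b_i-i).$$
Only finitely many sequences $(m_j)_{j\in J}$ occur, and we apply Lemma \ref{lem:count} to each of them.
\end{proof}

For the curves \eqref{eq:curve} the bound in (i) is always attained. When $N$ is small this uses the theorem of Jensen and Ranganathan quoted in the introduction.

\begin{cor}\label{cor:equality}
Let $C=C_c$ be nonsingular, and let $N$ be the order of $\eta$. Then $\dim W^r_d(C)=\rho^N_{g,r,d}$ whenever $r\geq 0$ and $g-d+r\geq 1$. The gonality of $C$ is $\min\{N,\lfloor(g+3)/2\rfloor\}$.
\end{cor}

\begin{proof}
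Suppose $N\geq\lfloor(g+3)/2\rfloor$. The proof of Theorem \ref{thm:main} (ii) shows that $\rho^N_{g,r,d}$ and $\rho_{g,r,d}$ are either equal or both negative, so both statements follow from that theorem.

Suppose $N<\lfloor(g+3)/2\rfloor$. There is a map $C\to\mathbb P^1$ of degree $N$. For $d<N$ we have $\rho^N_{g,1,d}=\max\{2d-g-2,\,d-N\}<0$, so the gonality is $N$. It remains to prove the lower bound for $\dim W^r_d(C)$. In characteristic zero the $N$-gonal locus in $\mathcal M_g$ is irreducible, so the bound follows from \cite{JR} and upper semicontinuity.

In positive characteristic, lift $E$ to an elliptic curve over the Witt ring of $k$. Its $N$-torsion subscheme is finite and flat. Hence, after a finite extension of the ring, $\eta$ lifts to an $N$-torsion point, whose order is necessarily $N$. The sections $\theta_j$ and the coefficients $c_j$ lift as well. Then \eqref{eq:curve} defines a smooth family with special fiber $C$, whose generic fiber is a curve of the same kind in characteristic zero. We conclude by upper semicontinuity again.
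\end{proof}

The next example shows that neither the condition on the order nor the existence of $P$ and $Q$ can be omitted from our criterion.

\begin{ex}
Let $k=\mathbb C$.

(1) Let $g\geq 3$ be odd and let $\eta$ have order $2$. The curve $w^g=f$ is smooth of genus $g$ by Lemma \ref{lem:smooth} (1). It is hyperelliptic, since $2P\sim 2Q$. Thus the single family of cyclic covers contains both hyperelliptic curves and Brill-Noether general ones.

(2) Let $g\geq 8$ be even, and let $C$ be a genus-$g$ double cover of an elliptic curve. Composing with an isogeny of degree $g/2$ gives a map of degree $g$ from $C$ to an elliptic curve. However, $C$ has a $\mathfrak g^1_4$, and $\rho_{g,1,4}=6-g<0$.
\end{ex}

We close by explaining why two distinct points are needed, and what the method does not reach.

\begin{rem}\label{rem:limits}
For a tangential cover $\pi\colon (C,P)\to E$ as in \cite{Tre}, the line $\pi^*H^1(E,\cO_E)\subset H^1(C,\cO_C)$ is spanned by the class of the principal part $u^{-1}$, where $u$ is a local parameter at $P$. In characteristic $p$ this line is stable under Frobenius. Hence the class of $u^{-p}$ is a multiple of the class of $u^{-1}$, and $h^0(\cO_C(pP))\geq 2$. Such a curve is never Brill-Noether general when $g>2p-2$. With two distinct points the order of $\eta$ takes the place of $p$, and this order can be arbitrarily large in every characteristic.

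Over a fixed finite field the order is bounded. If a marked elliptic cover is defined over $\mathbb F_q$, then $\cO_C(P-Q)$ is a rational point of the elliptic curve $\pi^*\widehat E$, so $N\leq q+1+2\sqrt q$. By Theorem \ref{thm:main} (ii), Brill-Noether generality then forces $g\leq 2q+4\sqrt q$. The range in Corollary \ref{cor:fields} (1) is therefore asymptotically the best that these curves can give. We do not know whether a fixed finite field carries smooth Brill-Noether general curves of arbitrarily large genus. Finally, our argument controls only dimensions, and we make no claim that the curves in Corollaries \ref{cor:cyclic} and \ref{cor:fields} satisfy the Petri condition.
\end{rem}

\end{document}
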